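\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Short Proof that Dense Edge-Ordered Graphs\\ Have Long Monotone Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{altitude} $f(G)$ of a graph $G$ is the minimum, over all orderings of $E(G)$, of the length of a longest path whose edges increase. In 2015, Milans proved that $f(K_n)\ge(\frac1{20}-o(1))(n/\lg n)^{2/3}$, and in 2018, Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran, and Wagner proved that $f(K_n)\ge n^{1-o(1)}$. We give a short, elementary proof of a bound that implies both: if $G$ has $n$ vertices and average degree $d$, then $f(G)\ge d/(22\lg^3(2n))$.
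\end{abstract}

\section{Introduction}

An \emph{edge-ordered graph} is a finite simple graph together with a total order on its edges. A path $v_0\ldots v_k$ in such a graph is \emph{monotone} if $v_0v_1<v_1v_2<\cdots<v_{k-1}v_k$; it has \emph{length} $k$ and \emph{ends} at $v_k$. The \emph{altitude} $f(G)$ is the greatest length of a monotone path that can be guaranteed however $E(G)$ is ordered. We write $\lg$ for the logarithm to base $2$.

The problem of determining $f(K_n)$ was posed by Chv\'atal and Koml\'os~\cite{CK} in 1971. Two years later, Graham and Kleitman~\cite{GK} gave a lower bound of order $\sqrt n$, and R\"odl~\cite{R} gave one of order $\sqrt d$ for all graphs of average degree $d$. In the other direction, Calderbank, Chung, and Sturtevant~\cite{CCS} showed in 1984 that $f(K_n)\le(\frac12+o(1))n$.

In 2015, Milans~\cite{M} raised the exponent in the lower bound. For an $n$-vertex graph of average degree $d$, he proved that $f(G)\ge(1-o(1))\frac{d}{4s}$ when $s=n^{1/3}(11\lg n)^{2/3}$ and $s^2/d\to0$. In particular, $f(K_n)\ge(\frac1{20}-o(1))(n/\lg n)^{2/3}$. He assigns heights to the edges using a \emph{height table}, builds a path in segments, and deletes each segment once it is built. The hard part is to bound how far heights drop under these deletions. This is done by transforming one table into another, encoding the transformation as a token game, and analyzing the game.

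In 2018, Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran, and Wagner~\cite{B} proved that $f(K_n)\ge n/2^{O(\sqrt{\log n\log\log n})}$, which is the best earlier bound that we know. They keep the height table and replace the token game with a shorter counting argument. To this they add a regularization lemma, a search for dense subgraphs reachable by short trails, and an induction over scales. In both papers, the bound on the drop caused by deleting even one vertex of $K_n$ has order at least $\sqrt n$, which is why vertices are deleted in batches.

In this paper, we define a height that drops by only $O(\log^3n)$ when a vertex is deleted. A path can then be built one vertex at a time, with no segments, token game, or regularization. The bound on the drop is a single induction using the AM--GM inequality. The result is that $f(G)\ge d/(22\lg^3(2n))$ (Theorem~\ref{thm:main}), from which we recover Milans's theorem with its explicit constants (Corollary~\ref{cor:milans}). The proof uses no earlier result on monotone paths.

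The plan of finding a large height, extending, and controlling the drop is due to Milans. Our height comes from \emph{water-filling}, a standard rule in online allocation (see~\cite{BDK}). Exponential potentials are also a standard tool in load balancing (see~\cite{PTW}). The ingredient we add is to undo a small fraction of the process at the midpoint of every dyadic interval of time.

\section{Heights and Monotone Paths}

Milans's height table can be viewed as a load-balancing process: the edges are taken in turn, and each is stacked on the endpoint that holds fewer edges. We start from a fractional form of this rule.

Let $x\in\mathbb R^{V(G)}$ be a vector of \emph{loads}. To \emph{pour} on an edge $uv$ is to divide one new unit of load between $u$ and $v$ so that their loads become as nearly equal as possible. Explicitly, $u$ receives $\sigma(x_v-x_u)$ and $v$ receives the rest, where
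\[
\sigma(r)=\min\bigl\{1,\max\{0,(1+r)/2\}\bigr\}.
\]
Pouring has the following two properties.
\begin{itemize}
\item[(P1)] If $v$ receives a positive amount, then afterward $x_u\ge x_v$.
\item[(P2)] Suppose that we pour on $uv$ in two load vectors $x$ and $y$, and let $\delta=x-y$. Then for some $\theta\in[0,1]$, the pair $(\delta_u,\delta_v)$ is replaced by $\bigl((1-\theta)\delta_u+\theta\delta_v,\ \theta\delta_u+(1-\theta)\delta_v\bigr)$.
\end{itemize}
For (P1), either the two loads become equal, or the whole unit goes to an endpoint that was lower by at least $1$. For (P2), since $\sigma$ is nondecreasing and $1$-Lipschitz, we have $\sigma(x_v-x_u)-\sigma(y_v-y_u)=\theta(\delta_v-\delta_u)$ for some $\theta\in[0,1]$.

Fix $n\ge2$, and put $L=\lceil2\lg n\rceil$ and $T=\{1,\ldots,2^{L-1}\}$. A \emph{labeled graph} is a graph on at most $n$ vertices whose edges have distinct labels in $T$ and are ordered by these labels. When a vertex is deleted, the remaining edges keep their labels, and $n$, $L$, and $T$ do not change.

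We divide $T$ into \emph{blocks} by repeated halving. The block of \emph{depth} $1$ is $T$, and for $j<L$, the left and right halves of a block of depth $j$ are blocks of depth $j+1$. The blocks of depth $L$ are the singletons.

\begin{definition}
Given a labeled graph $G$ and a load vector $x$, we \emph{process} a block $I$ as follows.
\begin{itemize}
\item If $I=\{t\}$, pour on the edge with label $t$, or do nothing if there is no such edge. This is \emph{step $t$}.
\item Otherwise, let $x^0$ be the current load vector. Process the left half of $I$, then replace $x$ by
\[
\tfrac1L\,x^0+\bigl(1-\tfrac1L\bigr)x,
\]
and then process the right half of $I$. The replacement is called a \emph{rollback}.
\end{itemize}
The \emph{run} of $G$ starts with $x=0$ and processes $T$. For $v\in V(G)$ and $t\in T$, the \emph{height} $h_G(v,t)$ is the value of $x_v$ immediately after step $t$ of the run.
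\end{definition}

Note that the processing of a block always finishes with a step, not a rollback. We first check that a constant fraction of the load survives the rollbacks.

\begin{lemma}\label{lem:high}
If a labeled graph $G$ has average degree $d$, then $h_G(v,2^{L-1})\ge d/(2e)$ for some vertex $v$.
\end{lemma}
\begin{proof}
If processing the left and right halves of a block raises the total load by $g_1$ and $g_2$, then processing the block raises it by $(1-1/L)g_1+g_2$. Each edge adds one unit, and its label lies in at most $L-1$ left halves. So the final total load is at least $(1-1/L)^{L-1}|E(G)|\ge|E(G)|/e$, and the final average load is at least $d/(2e)$.
\end{proof}

A \emph{drop} is a number of the form $h_G(v,t)-h_{G-w}(v,t)$, where $G$ is a labeled graph, $v$ and $w$ are distinct vertices of $G$, and $t\in T$. A bound on the drops turns height into length.

\begin{lemma}\label{lem:path}
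Suppose that $D>0$ and that every drop is at most $D$. If $G$ is a labeled graph, $v\in V(G)$, and $t\in T$, then $G$ has a monotone path of length at least $h_G(v,t)/D$ that ends at $v$ and has all its labels at most $t$.
\end{lemma}
\begin{proof}
We use induction on $|V(G)|$. Let $h=h_G(v,t)$. If $h\le0$, then the path consisting of $v$ alone suffices. Otherwise, consider the first operation in the run of $G$ after which $x_v\ge h$. It is not a rollback, since a rollback averages two earlier values of $x_v$. Hence it is a pour that increases $x_v$, on some edge $uv$ with label $t'\le t$. By (P1) we have $h_G(u,t')\ge h$, and therefore $h_{G-v}(u,t')\ge h-D$.

By induction, $G-v$ has a monotone path of length at least $h/D-1$ that ends at $u$ and has all its labels at most $t'$. These labels are less than $t'$, because $t'$ is the label of $uv$. Appending $uv$ gives the required path.
\end{proof}

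\section{The Drop Bound}

We compare the runs of $G$ and $G-w$ using an exponential potential. Pouring on a common edge cannot increase this potential, so only the edges at $w$ have a cost. The rollbacks allow us to charge the cost of an edge $vw$ to the term of $v$ at the \emph{start} of the run. Since $G$ is simple, each term is charged at most once.

\begin{lemma}\label{lem:drop}
Every drop is at most $L^2\lg(2n)$.
\end{lemma}
\begin{proof}
Let $w$ be a vertex of a labeled graph $G$, and let $U=V(G)\setminus\{w\}$. Carry out the runs of $G$ and $G-w$ side by side, with load vectors $x$ and $y$. At each moment, define the \emph{weight} of $v\in U$ to be $2^{(x_v-y_v)/L^2}$. Let $\Phi(t)$ be the total weight of $U$ immediately after step $t$. For a block $I$, let $N(I)$ be the set of vertices joined to $w$ by an edge with label in $I$.

We claim that if $I$ is a block of depth $j$, and $a_v$ is the weight of $v$ when the processing of $I$ begins, then
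\begin{equation}\label{eq:claim}
\Phi(t)\le\sum_{v\in U}a_v+\frac1{jL}\sum_{v\in N(I)}a_v\qquad\text{for all }t\in I.
\end{equation}
This implies the lemma. Indeed, for $I=T$ every $a_v$ is $1$, so $\Phi(t)\le2n$ for all $t$. In particular, each weight after step $t$ is at most $2n$, which says that $h_G(v,t)-h_{G-w}(v,t)\le L^2\lg(2n)$.

We prove \eqref{eq:claim} by downward induction on $j$. Suppose that $j=L$, so that $I=\{t\}$. If no edge has label $t$, then nothing changes. If an edge of $G-w$ has label $t$, then the total weight does not increase, by (P2) and convexity of the exponential function. If an edge $vw$ has label $t$, then only the weight of $v$ changes, and it is multiplied by at most $2^{1/L^2}\le1+1/L^2$. In each case \eqref{eq:claim} holds.

Now suppose that $j<L$. Let $I_1$ and $I_2$ be the left and right halves of $I$. For $t\in I_1$, the inductive hypothesis for $I_1$ already implies \eqref{eq:claim}. In particular, the weights $b_v$ after the last step of $I_1$ satisfy
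\begin{equation}\label{eq:left}
\sum_{v\in U}b_v\le\sum_{v\in U}a_v+\frac1{jL}\sum_{v\in N(I_1)}a_v.
\end{equation}
The rollback then changes the weight of $v$ to $a_v^{1/L}b_v^{1-1/L}$. Put $\gamma_v=1+\frac1{(j+1)L}$ for $v\in N(I_2)$, and $\gamma_v=1$ otherwise. For $v\in N(I_2)$ we have $\gamma_v^L\le e^{1/(j+1)}\le1+1/j$. For $t\in I_2$, the inductive hypothesis for $I_2$ and the weighted AM--GM inequality now give
\begin{align*}
\Phi(t)\le\sum_{v\in U}\gamma_v\,a_v^{1/L}b_v^{1-1/L}
&\le\frac1L\sum_{v\in U}\gamma_v^La_v+\Bigl(1-\frac1L\Bigr)\sum_{v\in U}b_v\\
&\le\frac1L\sum_{v\in U}a_v+\frac1{jL}\sum_{v\in N(I_2)}a_v+\Bigl(1-\frac1L\Bigr)\sum_{v\in U}b_v\\
&\le\sum_{v\in U}a_v+\frac1{jL}\sum_{v\in N(I_2)}a_v+\frac1{jL}\sum_{v\in N(I_1)}a_v,
\end{align*}
where the last line uses \eqref{eq:left}. Each vertex has at most one edge to $w$, so $N(I)$ is the disjoint union of $N(I_1)$ and $N(I_2)$. This proves \eqref{eq:claim}.
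\end{proof}

\section{Graphs of Large Average Degree}

\begin{theorem}\label{thm:main}
If $G$ has $n\ge2$ vertices and average degree $d$, then $f(G)\ge\dfrac{d}{22\lg^3(2n)}$.
\end{theorem}
\begin{proof}
Given an ordering of $E(G)$, label the edges $1,2,\ldots$ in that order. The labels lie in $T$, since $|E(G)|\le n^2/2\le2^{L-1}$. By Lemma~\ref{lem:high}, some height is at least $d/(2e)$. By Lemmas~\ref{lem:path} and~\ref{lem:drop}, there is a monotone path of length at least $d/(2eL^2\lg(2n))$. Finally, $L\le2\lg(2n)$ and $8e<22$.
\end{proof}

For complete graphs, this gives $f(K_n)\ge(\frac1{22}-o(1))\,n/\lg^3n$. The bound $f(K_n)\ge(\frac1{20}-o(1))(n/\lg n)^{2/3}$ of~\cite{M} and the bound $f(K_n)\ge n^{1-o(1)}$ of~\cite{B} follow at once. Milans's explicit inequality for general graphs~\cite[Theorem~4.1]{M} also follows, for every $n$, by comparing constants.

\begin{corollary}[Milans~\cite{M}]\label{cor:milans}
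If $G$ has $n$ vertices and average degree $d>2$, and $s=n^{1/3}(11\lg n)^{2/3}$, then
\[
f(G)>\frac d{4s}\Bigl(1-\frac2d\Bigr)\Bigl(1-\frac1s\Bigr)\Bigl(1-\frac{4s^2}{d-2}\Bigr).
\]
\end{corollary}
\begin{proof}
If $d-2\le4s^2$, then the right side is at most $0$, while $f(G)\ge1$. Otherwise the three factors in parentheses lie in $(0,1)$, so by Theorem~\ref{thm:main} it suffices to show that $4s/\lg^3(2n)\ge22$.

In this case $n>4s^2$, that is, $n>64(11\lg n)^4$. Starting from $\lg n\ge1$ and using this inequality three times gives $\lg n>19$, then $\lg n>36$, and then $\lg n>40$. The ratio $4s/\lg^3(2n)$ is increasing for $n\ge2^{40}$, and at $n=2^{40}$ it exceeds $4\cdot10^4\cdot57/41^3>22$.
\end{proof}

The proof of Theorem~\ref{thm:main} loses three logarithmic factors. One comes from the size $1/L$ of a rollback, one from the $L$ levels of the induction in Lemma~\ref{lem:drop}, and one from bounding a single weight by the total weight. We do not know whether $f(K_n)$ grows linearly in $n$.

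\end{document}
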